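# Every compact space is a continuous image of a homogeneous compactum without convergent sequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that every nonempty compact Hausdorff space is a continuous image of a homogeneous zero-dimensional compact Hausdorff space with no nontrivial convergent sequences. This solves van Douwen's problem: homogeneous compacta can have arbitrarily large cellularity. It also solves W. Rudin's problem: an infinite homogeneous compactum need not contain a nontrivial convergent sequence. Along the way we show that every nonempty zero-dimensional compactum is a direct factor of a homogeneous one.

## 1. Introduction

A *compactum* is a compact Hausdorff space, and a *Boolean space* is a zero-dimensional compactum. A space is *homogeneous* if its homeomorphism group acts transitively on it. We write $w(X)$ for weight and $c(X)$ for cellularity, the supremum of the sizes of disjoint families of nonempty open sets.

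De la Vega and Kunen [5] constructed a compact homogeneous S-space under CH. Its homogeneity comes from a theorem of Motorov and Dow–Pearl [6]: if $Z$ is a first countable Boolean space, then $Z^\omega$ is homogeneous. Without first countability, very few ways of producing homogeneous compacta have been available apart from compact groups. Two long-standing problems express this difficulty; see [2, 10, 15].

**Van Douwen's problem.** Is there a homogeneous compactum of cellularity greater than $\mathfrak c$? More strongly, is every compactum a continuous image of a homogeneous compactum?

**Rudin's problem.** Does every infinite homogeneous compactum contain a nontrivial convergent sequence?

### Previous results

Infinite compact groups have countable cellularity and contain nontrivial convergent sequences. Maurice [12] constructed homogeneous compact ordered spaces of cellularity $\mathfrak c$, and Milovich [13] constructed a path-connected homogeneous compactum of cellularity $\mathfrak c$. No larger cellularity was known; see [3, 14, 15].

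The standard compacta without convergent sequences, the infinite compact F-spaces, are never homogeneous. Kunen [10] proved that they remain inhomogeneous after multiplication by members of a large class of compacta, including all products of first countable compacta. Groznova and Sipacheva [9] extended this result. Uspenskii [16] showed that every space is a factor of a homogeneous space, but his construction does not preserve compactness.

To my knowledge, neither problem had been answered in any model of set theory.

### New results

The following theorems are proved in ZFC.

**Theorem A.** *Let $\lambda$ be an uncountable strong limit cardinal. Let $H_\lambda$ be the product of $\lambda$ copies of each nonempty Boolean space of weight less than $\lambda$, taken up to homeomorphism. Then $H_\lambda$ is homogeneous and $c(H_\lambda)=w(H_\lambda)=\lambda$.*

*In particular, for every nonempty Boolean space $K$ there is a nonempty Boolean space $Y$ such that $K\times Y$ is homogeneous.*

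Thus $\beta\omega$, $\beta\omega\setminus\omega$ and $\omega_1+1$ are factors, and hence retracts, of homogeneous compacta. Zero-dimensionality cannot be dropped: Motorov showed that the $\sin(1/x)$ continuum is not a retract of any homogeneous compactum (see [1, 2]).

**Theorem B.** *Every nonempty compactum $K$ is a continuous image of a homogeneous Boolean space $X$ with no nontrivial convergent sequences. If $\lambda>w(K)$ is an uncountable strong limit cardinal, one can arrange that $w(X)\le\lambda^{\aleph_0}$.*

Taking $K$ of cellularity greater than $\mathfrak c$ gives a single space that answers both problems. The passage from Theorem A to Theorem B uses the following object.

**Theorem C.** *For each uncountable strong limit cardinal $\lambda$ there are a Boolean space $G$ of weight at most $\lambda$ and a continuous surjection $q:G\to\omega+1$ such that:*

1. *the homeomorphisms $g$ of $G$ with $q\circ g=q$ act transitively on every fibre of $q$;*
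2. *$q$ has no continuous section.*

### Method

Given a Boolean space $P$ and a point $p\in P$, we construct a Boolean space $W$ such that the pointed space $(P,p)$ is a factor of $(W,w)$ for **every** $w\in W$. The product decomposition depends on $w$. In a large product of such spaces, every point then has every pointed factor, and homogeneity follows by rearranging factors. Theorem C comes from the same argument carried out over a convergent sequence.

The rearrangement is a form of the Eilenberg swindle, or Pełczyński's decomposition method. The idea of forcing a special configuration at every point by a pigeonhole argument was suggested by the compactum of Kunen, van Mill and Mills [11] that is covered by nowhere dense P-sets. Destroying convergent sequences along an inverse system is familiar from Fedorchuk's constructions. The proofs of Theorems A–C use only elementary facts about compact spaces [7].

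### Conventions

Fix an uncountable strong limit cardinal $\lambda$. An index set is *small* if its cardinality is less than $\lambda$. A space is *small* if its weight is less than $\lambda$. The power set $\mathcal P(A)$ carries the topology of $2^A$.

Let $Y$ be a Boolean space. A *space over $Y$* is a Boolean space $P$ with a continuous map to $Y$. Its fibre over $y$ is $P_y$. An *isomorphism over $Y$* is a homeomorphism commuting with the maps to $Y$.

The *fibre product* of a nonempty family of spaces over $Y$ is the closed subspace of their product consisting of the tuples whose coordinates all lie over the same point. We write $P\times_YF$ for a binary fibre product and $P^R_Y$ for a fibre power. If $C$ is a Boolean space, then $P\times C$ is a space over $Y$ through its first coordinate.

We repeatedly use two facts. A continuous bijection between compacta is a homeomorphism. A map into a product is continuous if each coordinate is defined by finitely many continuous formulas on clopen sets.

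## 2. The decomposition lemma

We start with a diagonal argument. Graphs have no loops or multiple edges.

**Lemma 2.1.** *For every nonempty small set $L$ there are a small graph $(V,E)$ and labels $\ell_e\in L$, for $e\in E$, with the following property. For every $\varphi:V\to L$, some edge $e=\{v,v'\}$ satisfies $\varphi(v)=\varphi(v')=\ell_e$.*

*Proof.* Put $\kappa=|L|+\aleph_0$. Let $V$ consist of all functions from ordinals below $\kappa^+$ into $L$. Then $|V|\le2^\kappa<\lambda$. Join $s$ to $t$ whenever $s$ is a proper initial segment of $t$, and give this edge the label $t(\operatorname{dom}s)$.

Given $\varphi$, define $b:\kappa^+\to L$ recursively by $b(\xi)=\varphi(b{\restriction}\xi)$. Choose $\xi<\eta$ with $b(\xi)=b(\eta)$. The edge $\{b{\restriction}\xi,b{\restriction}\eta\}$ is as required. ∎

For Theorem A, the next lemma is needed only when $Y$ is a point and the sets $U_\ell$ are the clopen neighbourhoods of a point of $P$. The general case, and the explicit form of $W$, will be used in Section 4.

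**Lemma 2.2.** *Let $L$ be a nonempty small set. There are a nonempty small set $R$, Boolean spaces $C_\ell$ ($\ell\in L$) whose product is small, points $\mathbf1_\ell\in C_\ell$, and closed sets*
$$\Gamma_\ell\subseteq\mathcal P(R)\times C_\ell,\qquad (R,\mathbf1_\ell)\in\Gamma_\ell,$$
*with the following property.*

*Let $P$ be any space over a Boolean space $Y$, and let $U_\ell\subseteq P$ be clopen for $\ell\in L$. Put*
$$W=\Big\{(a,c)\in P^R_Y\times\prod_{\ell\in L}C_\ell:\ \big(\{r:a_r\in U_\ell\},c_\ell\big)\in\Gamma_\ell\text{ for all }\ell\Big\}.\tag{1}$$
*Then for each $w\in W$ there are a space $F$ over $Y$ and an isomorphism $W\to P\times_YF$ over $Y$ that sends $w$ to a pair whose first coordinate lies in $\bigcap_\ell U_\ell$.*

The conditions in (1) are closed. Hence $W$ is a space over $Y$, and it is small if $P$ is small.

*Proof.* Take the labelled graph from Lemma 2.1. Put
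$$D=\mathbb Z^E,\qquad T_e=\{t\in D:t(e)=0\},\qquad E_\ell=\{e\in E:\ell_e=\ell\}.$$
The zero vector $0\in D$ belongs to every $T_e$. Write $\bar0$ for the zero sequence in $2^\omega$. Define
$$R=V\times D,\qquad C_\ell=(2^\omega)^{V\times E_\ell\times\mathcal P(D)},$$
and let $\mathbf1_\ell$ be the point all of whose digits are $1$. Let $\Gamma_\ell$ consist of the pairs $(A,c)$ such that, for every $e\in E_\ell$:

- $(v,t)\in A$ whenever $v\in V$ and $t(e)>0$;
- $\{v\}\times T\subseteq A$ whenever $c(v,e,T)\ne\bar0$;
- $c(v,e,T_e)$ begins with $1$ for at least one endpoint $v$ of $e$.

These conditions are closed and are satisfied by $(R,\mathbf1_\ell)$. The smallness requirements hold because $\lambda$ is a strong limit.

Now fix $P$ and the sets $U_\ell$, and abbreviate $U_{\ell_e}$ to $U_e$. For a nonempty $D'\subseteq D$ and closed sets $S_t\subseteq P$ ($t\in D'$), let $Z(S_t:t\in D')$ be the closed set of all
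$$(a,u)\in P^{D'}_Y\times(2^\omega)^{E\times\mathcal P(D')}$$
such that $a_t\in S_t$ for every $t\in D'$ and, for all $e$ and $T$,
$$u(e,T)\ne\bar0\quad\Longrightarrow\quad a_t\in U_e\text{ for all }t\in T.\tag{2}$$
Put
$$K_t=\bigcap\{U_e:t(e)>0\},\qquad Z=Z(K_t:t\in D).$$
An empty intersection means $P$, so $K_0=P$.

For $\zeta=(a,u)\in Z$, let $\rho(\zeta)=a_0$, and let $z_e(\zeta)$ be the first digit of $u(e,T_e)$. By (2),
$$z_e(\zeta)=1\quad\Longrightarrow\quad\rho(\zeta)\in U_e.\tag{3}$$
Grouping the coordinates in (1) according to the vertex $v$ identifies $W$ with
$$\big\{(\zeta_v)_{v\in V}\in Z^V_Y:\text{ every edge }e\text{ has an endpoint }v\text{ with }z_e(\zeta_v)=1\big\}.\tag{4}$$
All isomorphisms in the rest of the proof are over $Y$.

**Step 1. There is an isomorphism $Z\to P\times_YZ'$ whose first coordinate is $\rho$.**

Let $D'=D\setminus\{0\}$ and $Z'=Z(K_t:t\in D')$. Write $s*s'$ for the interleaving of two binary sequences. Interleaving is a homeomorphism $2^\omega\times2^\omega\to2^\omega$ that sends $(\bar0,\bar0)$ to $\bar0$.

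Send $(a,u)$ to $(a_0,(a{\restriction}D',u'))$, where, for $e\in E$ and $T\subseteq D'$,
$$u'(e,T)=\begin{cases}u(e,T)*u(e,T\cup\{0\})&\text{if }a_0\in U_e,\\ u(e,T)&\text{if }a_0\notin U_e.\end{cases}$$
This map is continuous. To see that it is a bijection onto $P\times_YZ'$, fix $a$, $e$ and $T\subseteq D'$.

If $a_0\in U_e$, the two instances of (2) for $T$ and $T\cup\{0\}$ are together equivalent to the single instance for $u'(e,T)$. If $a_0\notin U_e$, the instance for $T\cup\{0\}$ says exactly that $u(e,T\cup\{0\})=\bar0$, and the instance for $T$ is unchanged. In both cases the permitted pairs $(u(e,T),u(e,T\cup\{0\}))$ correspond bijectively to the permitted values of $u'(e,T)$.

**Step 2. For each edge $e$ there is an isomorphism**
$$\theta_e:\{\zeta\in Z:z_e(\zeta)=1\}\longrightarrow Z$$
**that preserves $z_{e'}$ for every $e'\ne e$.**

Let $\delta\in D$ be the unit vector at $e$. Then
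$$K_{t+\delta}=K_t\cap U_e\quad(t\in T_e),\qquad K_{t+\delta}=K_t\quad(t\notin T_e).$$
Consequently, deleting the first digit of $u(e,T_e)$ is an isomorphism from $\{z_e=1\}$ onto $Z(K_{t+\delta}:t\in D)$. Its inverse prefixes a $1$. This is permitted because in the latter space $a_t\in U_e$ for all $t\in T_e$.

Next, reindex by
$$a'_{t+\delta}=a_t,\qquad u'(e',T+\delta)=u(e',T)\quad(e'\in E,\ T\subseteq D).$$
This is an isomorphism from $Z(K_{t+\delta}:t\in D)$ onto $Z$. Let $\theta_e$ be the composite. For $e'\ne e$ we have $T_{e'}+\delta=T_{e'}$, so $\theta_e$ preserves $z_{e'}$.

**Step 3. For each vertex $v$ there is an isomorphism $W\to Z\times_YW'$ whose first coordinate is $\zeta_v$.**

Let $W'\subseteq Z_Y^{V\setminus\{v\}}$ be defined by the conditions in (4) for the edges not containing $v$. Send a point of $W$ to $(\zeta_v,(\zeta'_{v'})_{v'\ne v})$, where
$$\zeta'_{v'}=\begin{cases}\theta_e(\zeta_{v'})&\text{if }e=\{v,v'\}\in E\text{ and }z_e(\zeta_v)=0,\\ \zeta_{v'}&\text{otherwise.}\end{cases}$$
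At most one edge joins $v'$ to $v$, so this is unambiguous.

Fix $\zeta_v$. The condition for an edge $e=\{v,v'\}$ is vacuous if $z_e(\zeta_v)=1$. Otherwise it says exactly that $\zeta_{v'}$ lies in the domain of $\theta_e$. By Step 2, applying $\theta_e$ or its inverse does not affect the conditions for edges not containing $v$. The map is therefore a bijection onto $Z\times_YW'$. It is continuous because the cases are clopen.

**Step 4. Choice of the vertex.**

Let $w=(\zeta_v)_{v\in V}\in W$. We claim that $\rho(\zeta_v)\in\bigcap_\ell U_\ell$ for some $v$. Otherwise, for each $v$ choose $\varphi(v)\in L$ with $\rho(\zeta_v)\notin U_{\varphi(v)}$. Lemma 2.1 gives an edge $e=\{v,v'\}$ with $\varphi(v)=\varphi(v')=\ell_e$. By (3), $z_e(\zeta_v)=z_e(\zeta_{v'})=0$, contradicting (4).

For a vertex $v$ as in the claim, Steps 3 and 1 give the required isomorphism, with $F=Z'\times_YW'$. ∎

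## 3. Homogeneous products

Fix a small Boolean space $Y$ and a point $y\in Y$. A *pointed space over $(Y,y)$* is a pair $(P,p)$, where $P$ is a space over $Y$ and $p\in P_y$. Isomorphisms of pointed spaces preserve the distinguished points, and fibre products are pointed coordinatewise.

There are at most $\lambda$ isomorphism types of small pointed spaces over $(Y,y)$. Indeed, each embeds over $Y$ in $Y\times2^\kappa$ for some infinite $\kappa$ with $w(Y)\le\kappa<\lambda$. That space has at most $2^\kappa$ points and at most $2^\kappa$ closed subsets.

**Lemma 3.1.** *Let $\mathcal T$ be a nonempty class of small pointed spaces over $(Y,y)$, and let $\mathcal T_0$ be a set of representatives of its isomorphism types. Suppose that for each $(P,p)\in\mathcal T_0$ we have a space $W(P,p)$ over $Y$ such that, for every $w\in W(P,p)_y$,*
$$(W(P,p),w)\cong(P,p)\times_Y(F,f)\quad\text{for some }(F,f)\in\mathcal T.$$
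*Let $H$ be the fibre product of $\lambda$ copies of $W(P,p)$ for each $(P,p)\in\mathcal T_0$. Let $\Omega$ be the pointed fibre product of $\lambda$ copies of each member of $\mathcal T_0$.*

*Then $(H,x)\cong\Omega$ for every $x\in H_y$. In particular, the automorphisms of $H$ over $Y$ act transitively on $H_y$.*

*Proof.* Decompose each factor of $H$ at the corresponding coordinate of $x$. This expresses $(H,x)$ as a fibre product of $\lambda$ members of $\mathcal T$. Each isomorphism type occurs at least $\lambda$ times, and therefore exactly $\lambda$ times. Rearranging the factors gives $\Omega$. ∎

**Proof of Theorem A.** Let $Y$ be a point, and let $\mathcal T$ be the class of all small pointed Boolean spaces. Given $(P,p)\in\mathcal T$, apply Lemma 2.2 to the family of all clopen neighbourhoods of $p$.

The resulting space $W(P,p)$ is small. It is nonempty, since we can take $a_r=p$ and $c_\ell=\mathbf1_\ell$ for all $r$ and $\ell$. At each of its points it decomposes as $(P,p)\times(F,f)$. Here $F$ is small, being a continuous image of a small compactum.

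By Lemma 3.1, the nonempty space $H$ is homogeneous and is homeomorphic to the underlying space of $\Omega$. That space is $H_\lambda$, because each homeomorphism type of nonempty small Boolean spaces occurs exactly $\lambda$ times among its factors.

Clearly $w(H_\lambda)\le\lambda$. For each infinite $\kappa<\lambda$, the one-point compactification of a discrete space of size $\kappa$ is a factor of $H_\lambda$. Hence $\lambda\le c(H_\lambda)\le w(H_\lambda)\le\lambda$.

Finally, counting factors shows that
$$K\times H_\lambda\cong H_\lambda\tag{5}$$
whenever $K$ is a product of at most $\lambda$ nonempty small Boolean spaces. There are arbitrarily large strong limit cardinals, so the last assertion of the theorem follows. ∎

## 4. A fibrewise homogeneous map with no section

Let $B=(\omega\times\omega)\cup\{\infty\}$ be the one-point compactification of the discrete space $\omega\times\omega$. Thus $B\cong\omega+1$. In this section $n$ always denotes an isolated point of $B$.

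A *bundle* is a space over $B$ all of whose fibres are nonempty. No local triviality is assumed. Sections are required to be continuous, and distinguished points always lie over $\infty$.

We call $(P,p)$ a *factor* of $(W,w)$ if $(W,w)\cong(P,p)\times_B(F,f)$ for some $(F,f)$. This relation is transitive. If $W$ is a small bundle, then $P$ and $F$ are bundles and are continuous images of $W$, so they are small too.

We shall apply Lemma 3.1 to a class containing a pointed bundle with no section through its distinguished point. The difficulty is to keep the fibres of the spaces $W(P,p)$ over the isolated points nonempty. The class of tame bundles defined below is designed for this purpose.

### 4.1. A point through which no section passes

Let $\Xi=\omega\sqcup\omega^\omega$. This is a small set. For $n=(k,l)$ define two disjoint subsets of $\Xi$,
$$S_n^0=\{k\},\qquad S_n^1=\{\beta\in\omega^\omega:\beta(k)=l\},$$
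and put $\mathcal S_n=\{S_n^0,S_n^1\}$. Define $M\subseteq B\times\mathcal P(\Xi)$ by its fibres:
$$M_\infty=\mathcal P(\Xi),\qquad M_n=\{m\subseteq\Xi:m\supseteq S\text{ for some }S\in\mathcal S_n\}.$$
Each $M_n$ is closed and nonempty, so $M$ is a small bundle.

**Lemma 4.1.**

(a) *No section of $M$ passes through $(\infty,\varnothing)$.*

(b) *For each $\alpha\in\Xi$ there is a continuous map $\sigma_\alpha:B\to\mathcal P(\Xi)$ such that $\sigma_\alpha(\infty)=\varnothing$, and $\sigma_\alpha(n)\in\mathcal S_n$ whenever $\alpha\in S_n^0\cup S_n^1$.*

*Proof.* (a) Suppose that $m_n\in M_n$ and $m_n\to\varnothing$. Then each element of $\Xi$ belongs to $m_n$ for only finitely many $n$. For each $k$, choose $\beta(k)$ with $k\notin m_{(k,\beta(k))}$. The definition of $M$ now gives $\beta\in m_{(k,\beta(k))}$ for every $k$, a contradiction.

(b) Put $\sigma_\alpha(n)=S_n^{1-i}$ if $\alpha\in S_n^i$, and let $\sigma_\alpha$ take the value $\varnothing$ elsewhere. If $\xi\in\sigma_\alpha(n)$, then $\{\alpha,\xi\}=\{k,\beta\}$ for some $k\in\omega$ and $\beta\in\omega^\omega$, and $n=(k,\beta(k))$. Thus each $\xi$ belongs to $\sigma_\alpha(n)$ for at most one $n$. This proves continuity. ∎

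### 4.2. Tame bundles

**Definition.** A small bundle $P$ is *tame* if there are a nonempty small set $J$, continuous maps $\pi_j:P\to Q_j$ into Boolean spaces, and finite sets $\tau(j)\subseteq\Xi$, for $j\in J$, such that:

**(T1)** The map $(\pi_j)_{j\in J}$ restricts to a bijection $P_\infty\to\prod_jQ_j$.

**(T2)** For every $n$, every $S\in\mathcal S_n$ and every $(q_j)\in\prod_jQ_j$, there is $x\in P_n$ such that $\pi_j(x)=q_j$ whenever $\tau(j)\cap S=\varnothing$.

We call the maps $\pi_j$ *coordinates*, and $\tau(j)$ the *tag* of $\pi_j$. By (T1), all the spaces $Q_j$ have weight at most $w(P)$.

The bundle $M$ is tame. For each $\alpha\in\Xi$, take the truth value of "$\alpha\in m$" as a coordinate with tag $\{\alpha\}$. Condition (T2) holds because $m\cup S\in M_n$ for $S\in\mathcal S_n$.

**Proposition 4.2.** *If $P$ is tame and $p\in P_\infty$, then there is a tame bundle $W$ such that $(P,p)$ is a factor of $(W,w)$ for every $w\in W_\infty$.*

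*Proof.* Fix $J$, $\pi_j$, $Q_j$ and $\tau$ witnessing that $P$ is tame.

**Step 1. An auxiliary base.**

Put $I=\Xi\sqcup\Xi^\Xi$. For $i\in I$ define a continuous map $m^i:B\times\mathcal P(\Xi\times\Xi)\to\mathcal P(\Xi)$ by
$$\begin{aligned}m^\alpha(b,A)&=\{\xi:(\alpha,\xi)\in A\}\cup\sigma_\alpha(b)&&(\alpha\in\Xi),\\ m^f(b,A)&=\{\alpha:(\alpha,f(\alpha))\notin A\}&&(f\in\Xi^\Xi).\end{aligned}$$
Let
$$N=\{(b,A):m^i(b,A)\in M_b\text{ for all }i\in I\}.$$
This is a closed set, and $N_\infty=\{\infty\}\times\mathcal P(\Xi\times\Xi)$. It has the following two properties.

**(N1)** *For each $\nu\in N_\infty$ there is $i\in I$ with $m^i(\nu)=\varnothing$.*

Write $\nu=(\infty,A)$. If some row $\{\xi:(\alpha,\xi)\in A\}$ is empty, take $i=\alpha$. Otherwise take $i=f$, where $(\alpha,f(\alpha))\in A$ for all $\alpha$.

**(N2)** *Given $n$, $S\in\mathcal S_n$ and $A\subseteq\Xi\times\Xi$, there is $\nu=(n,A')\in N$ such that $A'$ agrees with $A$ on $(\Xi\setminus S)^2$ and $m^i(\nu)\supseteq S$ for all $i\in I\setminus S$.*

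Take
$$A'=\big(A\cup(\Xi\times S)\big)\setminus(S\times\Xi).$$
The rows of $A'$ indexed by $\alpha\notin S$ contain $S$, so $m^\alpha(\nu)\supseteq S$ for these $\alpha$. The rows indexed by elements of $S$ are empty, so $m^f(\nu)\supseteq S$ for every $f$. Finally, if $\alpha\in S$, then $m^\alpha(\nu)=\sigma_\alpha(n)\in\mathcal S_n$. Hence $\nu\in N$.

**Step 2. The factor property.**

Let $L_j$ be the set of pairs $(j,O)$, where $O$ is a clopen neighbourhood of $\pi_j(p)$ in $Q_j$. The set $L=\bigcup_jL_j$ is small. Take $R$, $C_\ell$ and $\Gamma_\ell$ from Lemma 2.2.

For each $i\in I$, apply that lemma over the base $N$, to the space $N\times_BP$ and the clopen sets
$$U^i_{(j,O)}=\{(\nu,x):\pi_j(x)\in O\ \text{ or }\ m^i(\nu)\cap\tau(j)\ne\varnothing\}.$$
Thus $m^i(\nu)$ switches off the requirements whose tags it meets. Call the resulting space $W^i$. Let $W^*$ be the fibre product over $N$ of the spaces $W^i$, and regard it also as a space over $B$.

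Suppose that $w\in W^*$ lies over $\nu\in N_\infty$. By (N1), choose $i$ with $m^i(\nu)=\varnothing$. By (T1), the only point of $\bigcap_\ell U^i_\ell$ over $\nu$ is $(\nu,p)$. Decompose $W^i$ at the $i$-th coordinate of $w$ using Lemma 2.2, and absorb all the other spaces $W^{i'}$ into the second factor. We obtain
$$W^*\cong(N\times_BP)\times_NF\cong P\times_BF$$
over $B$, with $w$ sent to a pair whose first coordinate is $p$. So $(P,p)$ is a factor of $(W^*,w)$.

This property persists when $W^*$ is multiplied by a Boolean space. It remains to find such a product that is tame.

**Step 3. Coordinates and tags.**

For each $j$ define two closed subsets of $Q_j^R\times\prod_{\ell\in L_j}C_\ell$:
$$\begin{aligned}Y_j^0&=\{(s,c):(\{r:s_r\in O\},c_\ell)\in\Gamma_\ell\text{ for all }\ell=(j,O)\in L_j\},\\ Y_j^1&=\{(s,c):(R,c_\ell)\in\Gamma_\ell\text{ for all }\ell\in L_j\}.\end{aligned}$$
Both contain the point given by $s_r=\pi_j(p)$ and $c_\ell=\mathbf1_\ell$. Notice that membership in $Y_j^1$ does not depend on $s$.

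Let $\varepsilon_{ij}(\nu)$ be $0$ if $m^i(\nu)\cap\tau(j)=\varnothing$, and $1$ otherwise. Since $\tau(j)$ is finite, $\varepsilon_{ij}$ is continuous on $N$.

By (1), a point of $W^*$ over $b\in B$ is a tuple $(\nu,(a^i,c^i)_{i\in I})$, with $\nu\in N_b$, $a^i\in(P_b)^R$ and $c^i\in\prod_\ell C_\ell$, subject exactly to the conditions
$$y_{ij}:=\big((\pi_j(a^i_r))_{r\in R},\ c^i{\restriction}L_j\big)\in Y_j^{\varepsilon_{ij}(\nu)}\qquad(i\in I,\ j\in J).\tag{6}$$

Put $Q'_j=(Y_j^0\times Y_j^1)^\omega$, and fix homeomorphisms
$$h_j^\varepsilon:Y_j^\varepsilon\times Q'_j\to Q'_j\qquad(\varepsilon=0,1).$$
Define
$$W=W^*\times\prod_{(i,j)\in I\times J}Q'_j,$$
and write $\eta_{ij}$ for the components in the second factor. All the index sets and weights involved are bounded by a single cardinal below $\lambda$, so $W$ is small.

Give $W$ the following continuous coordinates, where $\nu=(b,A)$.

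- For $(\alpha,\xi)\in\Xi\times\Xi$, take the truth value of "$(\alpha,\xi)\in A$". Its tag is $\{\alpha,\xi\}$.
- For $(i,j)\in I\times J$, take $h_j^{\varepsilon_{ij}(\nu)}(y_{ij},\eta_{ij})\in Q'_j$. Its tag is $\tau(j)\cup\{i\}$ if $i\in\Xi$, and $\tau(j)$ if $i\in\Xi^\Xi$.

**Step 4. Verification of (T1).**

Over $\infty$, the coordinates of the first kind specify an arbitrary $\nu\in N_\infty$, and hence all the numbers $\varepsilon_{ij}(\nu)$. The coordinates of the second kind then specify arbitrary elements $y_{ij}\in Y_j^{\varepsilon_{ij}(\nu)}$ and $\eta_{ij}\in Q'_j$. By (T1) for $P$, the family $(y_{ij})$ comes from exactly one family $(a^i,c^i)$. By (6), these data determine exactly one point of $W_\infty$.

**Step 5. Verification of (T2).**

Fix $n$ and $S\in\mathcal S_n$. Prescribe values for all the coordinates, namely a set $A\subseteq\Xi\times\Xi$ and elements $q_{ij}\in Q'_j$.

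Choose $\nu=(n,A')$ by (N2). It gives the prescribed value to every coordinate of the first kind whose tag misses $S$. Since $\nu\in N$, for each $i\in I$ we can choose $S(i)\in\mathcal S_n$ with $S(i)\subseteq m^i(\nu)$. By (N2), we may take $S(i)=S$ whenever $i\notin S$.

Write
$$\big(h_j^{\varepsilon_{ij}(\nu)}\big)^{-1}(q_{ij})=\big((s^{ij},c^{ij}),\eta_{ij}\big),$$
and define $c^i$ by $c^i{\restriction}L_j=c^{ij}$. For each $i$ and $r$, use (T2) for $P$ to choose $a^i_r\in P_n$ such that
$$\pi_j(a^i_r)=s^{ij}_r\quad\text{whenever }\tau(j)\cap S(i)=\varnothing.$$

We check (6). If $\tau(j)\cap S(i)=\varnothing$, then $y_{ij}=(s^{ij},c^{ij})$, so (6) holds. Otherwise $\varepsilon_{ij}(\nu)=1$. Then $y_{ij}$ has the same second component as $(s^{ij},c^{ij})\in Y_j^1$, so (6) holds again.

We have therefore constructed a point of $W_n$. If the tag of the coordinate $(i,j)$ misses $S$, then $i\notin S$, so $S(i)=S$ and $\tau(j)\cap S(i)=\varnothing$. That coordinate thus has the prescribed value $q_{ij}$. This proves (T2).

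Steps 4 and 5 also show that all fibres of $W$ are nonempty. Hence $W$ is a tame bundle. ∎

### 4.3. Proof of Theorem C

Let $\mathcal T$ be the class of all factors of pointed tame bundles. It contains $(M,(\infty,\varnothing))$.

Given $(P,p)\in\mathcal T$, choose a pointed tame bundle of which it is a factor, and apply Proposition 4.2 to that bundle. We get a tame bundle $W(P,p)$ such that, for every $w\in W(P,p)_\infty$,
$$(W(P,p),w)\cong(P,p)\times_B(F,f)$$
for some $(F,f)$. This $(F,f)$ is also a factor of a pointed tame bundle, so it belongs to $\mathcal T$.

Lemma 3.1 now gives a fibre product $H$ of $\lambda$ small bundles whose automorphisms over $B$ act transitively on $H_\infty$. All fibres of $H$ are nonempty. Moreover, $(M,(\infty,\varnothing))$ is a factor of $(H,x)$ for every $x\in H_\infty$.

If $s$ were a section of $H$, then projecting from $(H,s(\infty))$ onto this factor would give a section of $M$ through $(\infty,\varnothing)$. By Lemma 4.1(a), $H$ has no section.

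Let $G=H\times H_\lambda$. This is a bundle of weight at most $\lambda$ with no section. By Theorem A, its automorphisms over $B$ act transitively on $G_\infty=H_\infty\times H_\lambda$.

For isolated $n$, the fibre $H_n$ is a product of $\lambda$ nonempty small Boolean spaces. By (5), $G_n\cong H_\lambda$, so $G_n$ is homogeneous. Since $G_n$ is clopen in $G$, each of its homeomorphisms extends by the identity to an automorphism of $G$ over $B$. Identifying $B$ with $\omega+1$ completes the proof. ∎

## 5. Removing all convergent sequences

A convergent sequence that is not eventually constant has a subsequence whose terms are distinct from each other and from the limit. It therefore suffices to exclude continuous injections of $\omega+1$.

**Proposition 5.1.** *Let $\mu$ be an infinite cardinal with $\mu^{\aleph_0}=\mu$. Let $G$ be a Boolean space of weight at most $\mu$, and let $q:G\to\omega+1$ be a continuous surjection with properties 1 and 2 of Theorem C.*

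*Then every nonempty homogeneous Boolean space $X_0$ of weight at most $\mu$ is a continuous image of a homogeneous Boolean space of weight at most $\mu$ with no nontrivial convergent sequences.*

*Proof.* For a nonempty Boolean space $Y$, let $\mathcal C(Y)$ be the set of continuous maps $Y\to\omega+1$. Define
$$\Phi(Y)=\{(y,(t_f))\in Y\times G^{\mathcal C(Y)}:q(t_f)=f(y)\text{ for all }f\in\mathcal C(Y)\}.$$
This is a Boolean space, and the projection $\pi:\Phi(Y)\to Y$ is onto. A member of $\mathcal C(Y)$ is determined by a sequence of clopen sets. Hence $w(Y)\le\mu$ implies $w(\Phi(Y))\le\mu$.

**Claim 1.** *Let $x,x'\in\Phi(Y)$, and let $h$ be a homeomorphism of $Y$ with $h(\pi x)=\pi x'$. Then there is a homeomorphism $\tilde h$ of $\Phi(Y)$ with $\pi\tilde h=h\pi$ and $\tilde h(x)=x'$.*

Write $x=(y,(t_f))$ and $x'=(h(y),(t'_f))$. For each $f$, both $t_{f\circ h}$ and $t'_f$ lie over $f(h(y))$. Choose a homeomorphism $g_f$ of $G$ with $qg_f=q$ and $g_f(t_{f\circ h})=t'_f$. Put
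$$\tilde h\big(z,(s_f)_f\big)=\big(h(z),(g_f(s_{f\circ h}))_f\big).$$
Since $f\mapsto f\circ h$ permutes $\mathcal C(Y)$, this is a homeomorphism of $\Phi(Y)$ with the required properties.

**Claim 2.** *There is no continuous map $s:\omega+1\to\Phi(Y)$ such that $\pi s$ is injective.*

Suppose that there is. Choose pairwise disjoint clopen sets $O_k\subseteq Y$, for $k<\omega$, with $\pi s(k)\in O_k$ and $\pi s(\omega)\notin O_k$. Let $f$ take the value $k$ on $O_k$ and the value $\omega$ elsewhere. Then $f$ is continuous, and $f\pi s$ is the identity of $\omega+1$. The $f$-th coordinate of $s$ is therefore a continuous section of $q$, a contradiction.

Now define an inverse system $(X_\alpha)_{\alpha\le\omega_1}$, starting from $X_0$. Put $X_{\alpha+1}=\Phi(X_\alpha)$, and take inverse limits at limit ordinals. The space $X=X_{\omega_1}$ is Boolean, has weight at most $\mu$, and maps onto $X_0$.

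Let $x,x'\in X$, with projections $x_\alpha,x'_\alpha\in X_\alpha$. We recursively choose homeomorphisms $h_\alpha$ of $X_\alpha$ that commute with the bonding maps and send $x_\alpha$ to $x'_\alpha$. At $0$ use the homogeneity of $X_0$. At successors use Claim 1. At limits take the inverse limit of the earlier homeomorphisms. Then $h_{\omega_1}(x)=x'$, so $X$ is homogeneous.

Finally, suppose that $s:\omega+1\to X$ is a continuous injection. Its range is countable, so its projection to some $X_\alpha$ with $\alpha<\omega_1$ is already injective. Its projection to $X_{\alpha+1}$ contradicts Claim 2. ∎

**Proof of Theorem B.** Let $\lambda>w(K)$ be an uncountable strong limit cardinal, and put $\kappa=w(K)+\aleph_0$. The compactum $K$ is a continuous image of a nonempty closed subspace of $2^\kappa$ (see [7, Section 3.2]). That subspace is a factor of $H_\lambda$, so $H_\lambda$ maps onto $K$. By Theorems A and C, Proposition 5.1 applies with $X_0=H_\lambda$ and $\mu=\lambda^{\aleph_0}$. ∎

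In particular, taking $\lambda=\beth_\omega$ gives, in ZFC, an infinite homogeneous compactum of weight at most $\beth_{\omega+1}$ with no nontrivial convergent sequences.

## 6. Two further consequences

### Connected examples

The following argument is a version of Milovich's amalgam construction [13].

**Corollary 6.1.** *There are path-connected homogeneous compacta of arbitrarily large cellularity.*

*Proof.* Let $\mathbb T$ be the circle. For $\theta\in\mathbb T$, let $Y_\theta$ be the compactum obtained from $\mathbb T\times H_\lambda$ by collapsing $\{\theta\}\times H_\lambda$ to a point. Let $Y$ be the fibre product over $\mathbb T$ of all the spaces $Y_\theta$. It maps onto each $Y_\theta$, so $c(Y)\ge\lambda$.

Rotations of $\mathbb T$ lift to $Y$ by permuting the factors. Homeomorphisms of $H_\lambda$, applied independently in each factor, act transitively on each fibre of $Y\to\mathbb T$. So $Y$ is homogeneous.

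Represent two points of $Y$ as $([s,x_\theta])_\theta$ and $([s',x'_\theta])_\theta$. Choose a path $\gamma$ from $s$ to $s'$ that visits each $\theta\in\mathbb T$ at some time $t_\theta$. In the factor $Y_\theta$, follow $[\gamma(t),x_\theta]$ for $t\le t_\theta$ and $[\gamma(t),x'_\theta]$ for $t\ge t_\theta$. These coordinate paths form a path in $Y$ joining the two points. ∎

### An example of weight continuum

A *Q-set* is a set $\Delta\subseteq2^\omega$ all of whose subsets are relative $F_\sigma$-sets. Under $\mathrm{MA}+\neg\mathrm{CH}$ there are uncountable Q-sets, and every compactum of weight less than $\mathfrak c$ is sequentially compact (see [4, 8]). The weight in the next result is therefore optimal under $\mathrm{MA}+\neg\mathrm{CH}$.

**Corollary 6.2.** *If there is an uncountable Q-set, then there is an infinite homogeneous Boolean space of weight at most $\mathfrak c$ with no nontrivial convergent sequences.*

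*Proof.* Let $\Delta$ be an uncountable Q-set, and regard $2^\Delta$ as a group under addition modulo $2$. For $n<\omega$, let $V_n$ be the finite subgroup of functions $v$ such that $v(x)$ depends only on $x{\restriction}n$. Put $\epsilon_n(x)=x(n)$. Define a closed set $G\subseteq(\omega+1)\times2^\Delta$ by
$$G_n=\epsilon_n+V_n,\qquad G_\omega=2^\Delta.$$

Let $g\in2^\Delta$. Since $\Delta$ is a Q-set, it is covered by closed sets $F_k\subseteq2^\omega$ ($k<\omega$) such that $g$ has a constant value $i_k$ on $F_k\cap\Delta$. Put $g_n(x)=i_k$, where $k$ is least such that $F_k$ contains an extension of $x{\restriction}n$. Then $g_n\in V_n$ and $g_n\to g$.

Translation by $g_n$ over $n$ and by $g$ over $\omega$ is thus an automorphism of $G$. These automorphisms act transitively on $G_\omega$. Translation by $V_n$ on the single clopen fibre $G_n$ gives transitivity there.

Suppose that $\epsilon_n+v_n\to g$, with $v_n\in V_n$. For every $x\in\Delta$ there is $m$ such that
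$$x(n)=v_n(x)+g(x)\qquad(n\ge m).$$
Since $v_n(x)$ depends only on $x{\restriction}n$, the point $x$ is determined by $x{\restriction}m$ and the bit $g(x)$. This makes $\Delta$ countable, a contradiction. So $G$ has no continuous section.

Now apply Proposition 5.1 with $X_0=2^\omega$ and $\mu=\mathfrak c$. ∎
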